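\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\G}{\mathbf{G}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}

\newcounter{spec}
\newenvironment{thlist}{\begin{list}{\rm{(\roman{spec})}}
{\usecounter{spec}\labelwidth=20pt\itemindent=0pt\labelsep=10pt}}
{\end{list}}

\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{Th}{Theorem}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
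\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{Rm}[Th]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Quantization of $K_2$-Lagrangians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every $K_2$-Lagrangian subvariety of a symplectic torus is a component of the characteristic cycle of a holonomic $q$-difference module whose cycle is the same at all roots of unity.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

This paper deals with the problem of quantizing a Lagrangian subvariety of a torus by $q$-difference equations, which goes back to \cite{Kon} and \cite{GS}.

Let $T=\G_m^{2n}$ be the complex torus with coordinates $X_i,Y_i$ ($1\le i\le n$). The \emph{quantum torus} $\sA$ is the $\C[q^{\pm1}]$-algebra with invertible generators $x_i,y_i$, where $y_ix_i=qx_iy_i$ and all other pairs commute. When $q$ is specialized to a root of unity $\zeta$ of order $N$, it becomes an Azumaya algebra $\sA_\zeta$ over $T$, with $X_i=x_i^N$ and $Y_i=y_i^N$. A holonomic $\sA$-module $M$ without $\C[q^{\pm1}]$-torsion therefore has, for each $\zeta$, a \emph{characteristic cycle}
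\[c_\zeta(M)=N^{-n}\,[M/(q-\zeta)M],\]
which is an effective $n$-cycle on $T$ (see Definition \ref{d:cycle}). For $\zeta=1$ this is the classical limit of $M$.

In general $c_\zeta(M)$ moves with $\zeta$: for $n=1$, the equation $x=a$ gives the curve $X=a^N$. The subvarieties which can stay fixed are expected to be governed by the symbol
\[\sigma=\sum_{i=1}^n\{X_i,Y_i\},\]
whose norm residue is, up to sign, the Brauer class of $\sA_\zeta$. An irreducible subvariety $L\subset T$ of dimension $n$ is \emph{$K_2$-Lagrangian} if $\sigma$ is torsion in $K_2(\C(L))$. Kontsevich \cite{Kon} put forward this condition in connection with supports at roots of unity. Gukov and Su\l kowski \cite{GS} proposed it as the criterion for a plane curve to be quantizable; see also \cite{DGG} in higher dimension. We consider the following form of the question whether it is sufficient.

\begin{quote} (*) Does every $K_2$-Lagrangian occur in the characteristic cycle of a holonomic module for which this cycle is independent of $\zeta$?
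\end{quote}

Let us recall where the standard examples come from. The gluing equations of an ideal triangulation of a $3$-manifold describe the intersection of a product of lines $Z_j+W_j=1$ with a coset of a subtorus, and have a symplectic property discovered by Neumann and Zagier \cite{NZ}. The resulting subvarieties satisfy the condition on $\sigma$ \cite{CCGLS,DGG}. Dimofte \cite{Dim} proposed to quantize them by quantizing the lines and the subtorus separately and eliminating the auxiliary variables. This is closely related to the holonomicity of $q$-hypergeometric sums \cite{WZ,Sab}.

By Matsumoto's theorem, an arbitrary $K_2$-Lagrangian $L$ lifts, after a finite extension, to an intersection of the same kind. However, the intersection may have excess dimension along this lift, and then nothing ensures that $L$ survives quantization. We show that the excess can always be removed. We call the equations of such an intersection a \emph{gluing datum} (Definition \ref{d:datum}).

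We prove two theorems.

\begin{Th}[Th. \ref{t:trans}]\label{T1}
An irreducible subvariety $L\subset T$ of dimension $n$ is $K_2$-Lagrangian if and only if it is presented transversally by a gluing datum.
\end{Th}

\begin{Th}\label{T2} Let $L\subset T$ be $K_2$-Lagrangian.
\begin{enumerate}
\item (Cor. \ref{c:main}). There are a torsion-free holonomic $\sA$-module $M$, defined over $\Q$, and an effective cycle $C$ having $L$ as a component, such that
\[c_\zeta(M)=C\quad\text{for every root of unity }\zeta.\]
All components of $C$ are $K_2$-Lagrangian.
\item (Cor. \ref{c:curve}). Suppose that $n=1$ and that $L$ has irreducible equation $A(X,Y)=0$. There is an operator $\widehat A\in\sA$ with rational coefficients whose reduced norm at every root of unity is a nonzero multiple of $A(X,Y)$.
\end{enumerate}
\end{Th}

Thus (*) has a positive answer in all dimensions, with no hypothesis on the geometry of $L$.

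For Theorem \ref{T1}, we add to a given expression of $\sigma$ some pairs of Steinberg relations which cancel each other. They encode the additions needed to evaluate a minimal polynomial, in the manner of the constructions of von Staudt and Mn\"ev \cite{Mnev}, and make the configuration infinitesimally rigid. The room left in the choice of the subtorus is then used to achieve transversality. For Theorem \ref{T2}, we quantize a gluing datum along the lines of \cite{Dim}, but move the lines in a one-parameter family and pass to the limit. This gives control of the cycle at every root of unity.

\begin{Rm}
Theorem \ref{T2} does not say that $C$ is a multiple of $L$: the construction produces further components. We do not prove that the condition on $\sigma$ is necessary for arbitrary holonomic modules with constant cycle. Nor do we address the prediction of \cite{GS} that a quantization is computed by topological recursion.
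\end{Rm}

\subsection*{Notation and conventions}
Varieties are over $\C$ and subvarieties are closed. Modules are left modules. We put $R=\C[q^{\pm1}]$; for an $\sA$-module, \emph{torsion-free} refers to $R$. The letter $\zeta$ denotes a root of unity, possibly $1$, and $N$ its order. We write $M_\zeta=M/(q-\zeta)M$, and $M[f]$ for the kernel of a central element $f$ on $M$.

\section{Holonomic modules and symbols}

\subsection{Holonomic modules}
The algebra $\sA$ is noetherian, being an iterated skew Laurent extension of $R$. The algebra $\sA_\zeta$ is a domain, and is finite over its centre $\sO(T)$. So if $M$ is a finitely generated $\sA$-module, $M_\zeta$ is a coherent sheaf on $T$. The dimension of its support is its Gelfand--Kirillov dimension.

The following definition is the usual one \cite{Sab}.

\begin{definition}
A finitely generated $\sA$-module $M$ is \emph{holonomic} if $M\otimes_R\C(q)$ has Gelfand--Kirillov dimension at most $n$ over $\C(q)$.
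\end{definition}

\begin{lemma}\label{l:hol}
A finitely generated torsion-free $\sA$-module $M$ is holonomic if and only if $\dim\Supp M_\zeta\le n$ for all $\zeta$.
\end{lemma}

\begin{proof}
Fix generators $e_1,\dots,e_s$. For $\gamma\in\N^{4n}$, let $u^\gamma$ be the corresponding ordered monomial in the $4n$ letters $x_i^{\pm1},y_i^{\pm1}$. Let $M_{\le d}$ be the $R$-span of the $u^\gamma e_l$ with $|\gamma|\le d$. It is free, and its rank bounds the dimension of its image in $M_\zeta$. This proves ``only if''.

For the converse, order the pairs $(\gamma,l)$ first by $|\gamma|$, then by $l$, then lexicographically. We get a filtration of $M$ with successive quotients $R/J_{\gamma,l}$. Since the letters commute up to units, $J_{\gamma,l}\subset J_{\gamma+\gamma',l}$. By Dickson's lemma, some nonzero $f\in R$ lies in all the nonzero $J_{\gamma,l}$. After inverting $f$ the successive quotients are free, so every $M_{\le d}$ becomes a direct summand. If $f(\zeta)\ne0$, the above bound is therefore an equality for all $d$.
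\end{proof}

\begin{definition}\label{d:cycle}
For $M$ torsion-free and holonomic, we put
\[c_\zeta(M)=N^{-n}\sum_S \ell_S(M_\zeta)\,[S],\]
where $S$ runs through the irreducible subvarieties of $T$ of dimension $n$, and $\ell_S$ is the length over $\sO_{T,S}$ of the stalk at the generic point of $S$.
\end{definition}

\subsection{Symbols}
We use the following classical facts; see \cite{BT} and \cite[Ch. III, \S\S 6, 7]{Wei}.

\begin{prop}\label{p:K2} Let $F$ be a field.
\begin{enumerate}
\item $K_2(F)$ is the quotient of $F^\times\otimes F^\times$ by the subgroup generated by the $u\otimes(1-u)$, $u\ne0,1$. One has $\{u,-u\}=0$.
\item For any extension $F'/F$, the kernel of $K_2(F)\to K_2(F')$ is torsion.
\item If $F$ is algebraically closed, $K_2(F)$ is torsion-free.
\item A discrete valuation of $F$ with uniformizer $\pi$ and residue field $\kappa$ gives a homomorphism $K_2(F)\to K_2(\kappa)$ sending $\{\pi^au,\pi^bu'\}$ to $\{\bar u,\bar u'\}$, for units $u,u'$.
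\end{enumerate}
\end{prop}

If $S\subset T$ is irreducible and $\sigma$ is torsion in $K_2(\C(S))$, then the symplectic form $\sum d\log X_i\wedge d\log Y_i$ vanishes on the smooth locus of $S$. Hence $\dim S\le n$.

\section{Gluing data and transversality}

\subsection{Gluing data}\label{s:data}
For $r\ge0$, let $\wt T=T\times\G_m^{2r}$, with additional coordinates $Z_j,W_j$ ($1\le j\le r$). Let $\Lambda$ be its character group and $V=\Hom(\Lambda,\Q)$. We view
\[\Omega=\sum_i X_i\wedge Y_i-\sum_j Z_j\wedge W_j\in\textstyle\bigwedge^2\Lambda\]
as a symplectic form on $V$. A subgroup $\Theta\subset\Lambda$ is \emph{Lagrangian} if it is the annihilator of a Lagrangian subspace of $V$. It is then a direct summand of rank $n+r$, and $\Omega$ maps to $0$ in $\bigwedge^2(\Lambda/\Theta)$.

We embed $\wt T$ in $T\times(\P^2)^r$ by means of the $(Z_j:W_j:1)$, and write $\pr$ for any projection which forgets $(\P^2)^r$. For $(a,b)\in\G_m^r\times\G_m^r$, let $P_{a,b}\subset T\times(\P^2)^r$ be the product of $T$ and the $r$ projective lines
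\[a_jZ_j+b_jW_j=1.\]
We put $P=P_{1,1}$.

\begin{definition}\label{d:datum}\
\begin{enumerate}
\item A \emph{gluing datum} is a triple $(r,\Theta,m)$, where $\Theta\subset\Lambda$ is Lagrangian and $m>0$ is an even integer. We attach to it the smooth group
\[H=\{t\in\wt T\mid\theta(t)^m=1\text{ for all }\theta\in\Theta\}\]
of dimension $n+r$, its closure $\ol H$ in $T\times(\P^2)^r$, and the closed subset $\Sigma=\pr(\ol H\cap P)$ of $T$.
\item Let $L\subset T$ be irreducible of dimension $n$. The datum \emph{presents $L$ transversally} if $H$ and $P$ meet transversally at some point lying over the generic point of $L$.
\end{enumerate}
\end{definition}

\begin{prop}\label{p:iso}
For any irreducible subvariety $S\subset\Sigma$, the symbol $\sigma$ is torsion in $K_2(\C(S))$. In particular, $\dim\Sigma\le n$.
\end{prop}

\begin{proof}
Take $\xi\in\ol H\cap P$ over the generic point of $S$, and a component $H_0$ of $H$ whose closure contains $\xi$. The elements of $\Theta$ restrict to roots of unity on $H_0$. As $\Omega$ vanishes in $\bigwedge^2(\Lambda/\Theta)$, the element $\sigma-\sum_j\{Z_j,W_j\}$ is torsion in $K_2(\C(H_0))$.

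If $\xi$ is the generic point of $H_0$, then $W_j=1-Z_j$ on $H_0$ and we conclude by Proposition \ref{p:K2} (2). Otherwise, choose a discrete valuation of $\C(H_0)$ centred at $\xi$, with residue field $\kappa\supset\C(S)$. The $X_i,Y_i$ are units for it. Since $\xi\in P$, one of the following holds for each $j$:
\begin{itemize}
\item $Z_j,W_j$ are units whose residues have sum $1$;
\item one of $Z_j,W_j$ is a unit with residue $1$;
\item $W_j/Z_j$ is a unit with residue $-1$.
\end{itemize}
In all cases the map of Proposition \ref{p:K2} (4) kills $\{Z_j,W_j\}$. So $\sigma$ is torsion in $K_2(\kappa)$, hence in $K_2(\C(S))$.
\end{proof}

\subsection{Rigid sets}
In this subsection, $X_i,Y_i$ are nonzero elements of a field of characteristic zero, and $F$ is a finite extension of the field $F_0$ which they generate over $\Q$. For a finite set $U\subset F\setminus\{0,1\}$, let $\Gamma_U\subset F^\times$ be the group generated by $-1$, the $X_i,Y_i$, and the $u,1-u$ for $u\in U$.

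\begin{definition}
The set $U$ is \emph{rigid} if there is no nonzero homomorphism $v:\Gamma_U\to F$ such that
\begin{equation}\label{e:rigid}
v(X_i)=v(Y_i)=0,\qquad u\,v(u)+(1-u)\,v(1-u)=0
\end{equation}
for all $i$ and all $u\in U$.
\end{definition}

The second relation is the one satisfied by logarithmic derivatives. Imposed for all $u\in F\setminus\{0,1\}$, it gives the well-known presentation of $\Omega^1_{F/\Q}$ as a quotient of $F\otimes F^\times$ (see \cite{Cat}). We need a finite version, in which the new relations also control the new generators they introduce.

\begin{lemma}\label{l:rigid}
Any finite set $U_0\subset F\setminus\{0,1\}$ is contained in a rigid one.
\end{lemma}

\begin{proof}
Write $F=F_0(\rho)$ with $\rho\ne0,1$; we may assume $\rho\in U_0$. Consider integral polynomials $g$ in $2n+1$ variables. We denote by $\bar g\in F$ the value at $(X,Y,\rho)$ and by $g'$ the derivative in the last variable. Clearing denominators in the minimal polynomial of $\rho$, we find $f$ with $\bar f=0$ and $\ol{f'}\ne0$. For $u\in U_0$, write $u=\bar g_u/\bar h_u$, so that $1-u=(\bar h_u-\bar g_u)/\bar h_u$.

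Write each of the polynomials $f$, $g_u$, $h_u$, $h_u-g_u$ as an ordered sum of monomials with coefficients $\pm1$. A \emph{step} is a pair $(a,b)$, where $a$ is the value of a partial sum and $b$ is the value of the next monomial; note that $b\ne0$. Let $U$ consist of $U_0$ and of the elements $-b/a$, for all steps with $a\ne0$ and $a+b\ne0$. The values of the monomials lie in $\Gamma_U$. Since $1+b/a=(a+b)/a$, so do, by induction, the nonzero values of the partial sums. Conversely, these values generate $\Gamma_U$ together with $-1$ and the $X_i,Y_i$.

Let $v$ satisfy \eqref{e:rigid}. Put $\delta(c)=c\,v(c)$ for $c\in\Gamma_U$, and $\delta(0)=0$. Then $\delta$ satisfies the Leibniz rule and kills $-1,X_i,Y_i$. For every step we have
\[\delta(a+b)=\delta(a)+\delta(b).\]
This is clear if $a=0$ or $a+b=0$; otherwise it is relation \eqref{e:rigid} for $u=-b/a$, multiplied by $a$. By induction,
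\[\delta(\bar g)=\ol{g'}\,\delta(\rho)\]
for all our monomials and partial sums $g$. Taking $g=f$ gives $\delta(\rho)=0$. Hence $\delta$ vanishes on a set of generators of $\Gamma_U$, and $v=0$.
\end{proof}

\subsection{Transversal presentations}

\begin{thm}\label{t:trans}
For an irreducible subvariety $L\subset T$ of dimension $n$, the following are equivalent.
\begin{thlist}
\item $L$ is $K_2$-Lagrangian.
\item Some gluing datum presents $L$ transversally.
\end{thlist}
\end{thm}

\begin{proof}
If (ii) holds, then $L\subset\Sigma$ and (i) follows from Proposition \ref{p:iso}.

Assume (i). Let $F_0\subset\C(L)$ be the field generated over $\Q$ by the functions $X_i,Y_i$. By Proposition \ref{p:K2} (2) and (3), $\sigma$ vanishes in $K_2(F)$ for a finite extension $F$ of $F_0$, which we embed in an algebraic closure of $\C(L)$. By Proposition \ref{p:K2} (1), there are $u_1,\dots,u_r\in F\setminus\{0,1\}$ such that
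\begin{equation}\label{e:wedge}
\sum_i X_i\wedge Y_i=\sum_j u_j\wedge(1-u_j)\quad\text{in }\textstyle\bigwedge^2(F^\times\otimes\Q).
\end{equation}
Here repetitions are allowed, and signs have been absorbed by exchanging $u_j$ and $1-u_j$. Appending a pair $u,1-u$ to the list preserves \eqref{e:wedge}. By Lemma \ref{l:rigid}, we may therefore assume that the set $U=\{u_1,\dots,u_r\}$ is rigid.

Let $\xi\in\wt T(F)$ be the point with coordinates $X_i,Y_i$ and $Z_j=u_j$, $W_j=1-u_j$. It defines a point of $P$ over the generic point of $L$. Evaluation at $\xi$ is a homomorphism $e:\Lambda\to\Gamma_U$ with finite cokernel. It identifies $V_0=\Hom(\Gamma_U,\Q)$ with a subspace of $V$, which is isotropic by \eqref{e:wedge}.

Use logarithmic coordinates to identify the tangent space of $\wt T$ at $\xi$ with $V_F=V\otimes F$. The tangent space of $P$ is
\[\Pi=\{v\in V_F\mid u_jv(Z_j)+(1-u_j)v(W_j)=0\text{ for all }j\}.\]
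A line in a symplectic plane is its own orthogonal, so
\[\Pi^\perp=\{v\in\Pi\mid v(X_i)=v(Y_i)=0\text{ for all }i\}.\]
This subspace is isotropic, and the rigidity of $U$ says precisely that
\begin{equation}\label{e:V0}
V_{0,F}\cap\Pi^\perp=0.
\end{equation}

The image $J$ of $\Pi^\perp\cap V_{0,F}^\perp$ in the symplectic space $(V_0^\perp/V_0)_F$ is isotropic. The Lagrangian subspaces meeting $J$ trivially form a nonempty open subset of the Lagrangian Grassmannian, in which the $\Q$-points are Zariski dense. Choose one defined over $\Q$, and let $V_1\subset V_0^\perp$ be its inverse image. Then $V_1$ is a Lagrangian subspace of $V$ containing $V_0$. Moreover $V_{1,F}\cap\Pi^\perp\subset V_{0,F}$, so $V_{1,F}\cap\Pi^\perp=0$ by \eqref{e:V0}. Taking orthogonals, we get
\begin{equation}\label{e:trans}
V_{1,F}+\Pi=V_F.
\end{equation}

Let $\Theta$ be the annihilator of $V_1$. Since $V_1\supset V_0$, the group $e(\Theta)$ is finite; let $m$ be an even multiple of its order. For the datum $(r,\Theta,m)$ we have $\xi\in H$, and the tangent space of $H$ at $\xi$ is $V_{1,F}$. So \eqref{e:trans} is the required transversality.
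\end{proof}

\subsection{The cycle of a gluing datum}\label{s:cycle}
Fix a gluing datum. Since $\dim H=n+r$ and $\dim(\ol H\setminus H)<n+r$, and since the lines of $\P^2$ have no base point, we have
\begin{equation}\label{e:gen}
\dim(H\cap P_{a,b})\le n,\qquad\dim\big((\ol H\setminus H)\cap P_{a,b}\big)<n
\end{equation}
for $(a,b)$ in a dense open subset of $\G_m^{2r}$. The one-parameter subgroups are Zariski dense in a torus, so we can fix one,
\[a_j=\tau^{\alpha_j},\qquad b_j=\tau^{\beta_j}\qquad(\alpha_j,\beta_j\in\Z),\]
which meets this open subset. Then \eqref{e:gen} holds over $\C(\tau)$.

Let $\ol I\subset\ol H\times\G_m$ be the closed subscheme whose fibre over $\tau$ is $\ol H\cap P_{a,b}$, and let $I=\ol I\cap(H\times\G_m)$. Push forward the $n$-dimensional cycle of the generic fibre $\ol I_{\C(\tau)}$ to $T_{\C(\tau)}$, and let $D$ be the closure of the result in $T\times\G_m$. This is an effective $(n+1)$-cycle whose components dominate $\G_m$.

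\begin{definition}\label{d:C}
The \emph{cycle} of the datum is the effective $n$-cycle
\[C=m^{n+r}\,D\cdot\{\tau=1\}\]
on $T$.
\end{definition}

\begin{prop}\label{p:C}
All components of $C$ are $K_2$-Lagrangian. If the datum presents $L$ transversally, then $L$ is one of them.
\end{prop}

\begin{proof}
The support of $D$ lies in the closed set $\pr(\ol I)$, so that of $C$ lies in $\Sigma$. The first claim follows from Proposition \ref{p:iso}.

Let $\xi$ be a point of transversal intersection over the generic point of $L$. The map $I\to\G_m$ is smooth of relative dimension $n$ at $(\xi,1)$. Hence the component $I'$ of $I$ through this point has dimension $n+1$ and dominates $\G_m$. The closure of $\pr(I')$ contains $L\times\{1\}$ strictly, so it also has dimension $n+1$, and is a component of $D$. As $D$ is effective, $L$ is a component of $C$.
\end{proof}

\section{Modules with constant cycle}

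\subsection{The result and its corollaries}

\begin{thm}\label{t:quant}
Let $C$ be the cycle of a gluing datum. There is a torsion-free holonomic $\sA$-module $M$, defined over $\Q$, such that $c_\zeta(M)=C$ and $\Supp M_\zeta\subset\Sigma$ for every root of unity $\zeta$.
\end{thm}

We prove this in \S\S\ref{s:lemmas} and \ref{s:proof}. Let us first see how it implies Theorem \ref{T2}.

\begin{cor}\label{c:main}
Every $K_2$-Lagrangian $L$ is a component of an effective cycle $C$, with $K_2$-Lagrangian components, such that $C=c_\zeta(M)$ for some torsion-free holonomic $M$ defined over $\Q$ and all $\zeta$.
\end{cor}

\begin{proof}
Apply Theorem \ref{t:trans}, Proposition \ref{p:C} and Theorem \ref{t:quant}.
\end{proof}

\begin{cor}\label{c:curve}
Let $n=1$, and let $A\in\sO(T)$ be an irreducible equation of a $K_2$-Lagrangian $L$. There is $\widehat A\in\sA$ with rational coefficients such that, for all $\zeta$, the reduced norm of its image $\widehat A_\zeta\in\sA_\zeta$ is a nonzero multiple of $A$.
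\end{cor}

\begin{proof}
Take $M$ as in Corollary \ref{c:main}, with generators $e_1,\dots,e_s$ defined over $\Q$. Since $M^s$ is holonomic and $\sA$ is not, some $\widehat A\ne0$ with rational coefficients kills $(e_1,\dots,e_s)$. As $M$ is torsion-free, we may assume that the coefficients of $\widehat A$ in $\Q[q^{\pm1}]$ have no common factor. Then $\widehat A_\zeta\ne0$, and $\Nrd(\widehat A_\zeta)\ne0$ because $\sA_\zeta$ is a domain. Finally $M_\zeta$ is a quotient of $(\sA_\zeta/\sA_\zeta\widehat A_\zeta)^s$, so $\Nrd(\widehat A_\zeta)$ vanishes on $\Supp M_\zeta\supset L$.
\end{proof}

From now on we fix a gluing datum and keep the notation of \S\ref{s:cycle}.

\subsection{Three lemmas}\label{s:lemmas}
Let $\sB$ be obtained from $\sA$ by adjoining invertible elements $z_j,w_j$ ($1\le j\le r$), with $z_jw_j=qw_jz_j$ and all other new pairs commuting. The algebra $\sB_\zeta$ is finite over its centre $\sO(\wt T)$, where $Z_j=z_j^N$ and $W_j=w_j^N$.

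The monomials of $\sB$ are indexed by $\Lambda$ up to powers of $q$. Their commutators are given by an alternating form on $\Lambda$ which is, up to sign, the inverse of $\Omega$. This form vanishes on $\Theta$. So if $\theta_1,\dots,\theta_{n+r}$ is a basis of $\Theta$, monomials $v_1,\dots,v_{n+r}$ with these indices commute. Put
\[E=\bigoplus_{c}\;\sB\Big/\sum_{i}\sB\,(v_i^m-q^{c_i}),\qquad c\in\{0,\dots,m-1\}^{n+r},\]
and write $1_c$ for the generator of the summand of index $c$. Each summand is free over $R$, with a basis of monomials indexed by $\Lambda/\Theta^m$. The monomials of $\sB$ permute this basis up to powers of $q$.

\begin{lemma}\label{l:E}
The $\sO(\wt T)$-module $E_\zeta$ is a vector bundle of rank $(mN)^{n+r}$ on $H$.
\end{lemma}

\begin{proof}
In $\sB_\zeta$ we have $v_i^N=\epsilon_i\theta_i$ with $\epsilon_i=\pm1$. Since $\Theta$ is a direct summand of $\Lambda$, the commutative subalgebra $\sO(\wt T)[v_1,\dots,v_{n+r}]$ is the Kummer cover of $\wt T$ defined by these equations, and $\sB_\zeta$ is a free right module of rank $N^{n+r}$ over it. Hence $E_\zeta$ is the direct image of a free module of rank $N^{n+r}$ on the disjoint union, over all $c$, of the subschemes $\{v_i^m=\zeta^{c_i}\text{ for all }i\}$ of this cover. As $m$ is even, this union is finite \'etale over $H$. It remains to see that its degree is everywhere $m^{n+r}$.

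Fix $t\in H(\C)$ and an index $i$. The $N$-th roots of $\epsilon_i\theta_i(t)$ are $\lambda\zeta^l$ ($0\le l<N$) for some $\lambda$, and $\lambda^m=\zeta^b$ for some integer $b$. We must count the pairs $(l,c_i)$ with $c_i-ml\equiv b\pmod N$. The numbers $c_i-ml$ run once through $mN$ consecutive integers, so there are $m$ such pairs.
\end{proof}

Consider the commuting elements
\[s_j=\tau^{\alpha_j}z_j+\tau^{\beta_j}w_j\in\sB[\tau^{\pm1}].\]
They commute with $\sA$. Let $K^\infty$ be the Koszul complex of $s_1-1,\dots,s_r-1$ acting on $E[\tau^{\pm1}]$. By the $q$-binomial formula, in $\sB_\zeta[\tau^{\pm1}]$ we have
\begin{equation}\label{e:binom}
s_j^N=f_j,\quad\text{where }f_j=\tau^{N\alpha_j}Z_j+\tau^{N\beta_j}W_j.
\end{equation}
Let $I_N$, $\ol I_N$ and $D_N$ be the pullbacks of $I$, $\ol I$ and $D$ under $\tau\mapsto\tau^N$. Thus $I_N$ is defined in $H\times\G_m$ by the equations $f_j=1$.

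\begin{lemma}\label{l:open}
The homology of $K^\infty_\zeta\otimes_{\C[\tau^{\pm1}]}\C(\tau)$ is concentrated in degree $0$, where it is a vector bundle of rank $m^{n+r}N^n$ on $(I_N)_{\C(\tau)}$.
\end{lemma}

\begin{proof}
We work over $\C(\tau)$. By \eqref{e:binom}, the $f_j-1$ kill the homology, so we may restrict to the open subset $H^\circ\subset H$ where the $f_j$ are invertible. Let $H'\to H^\circ$ be the \'etale cover of degree $N^r$ defined by \eqref{e:binom}. The action of the $s_j$ makes $E_\zeta$ a module on $H'$, which is locally free by Lemma \ref{l:E}.

Conjugation by $z_jw_j^{-1}$ multiplies $s_j$ by $\zeta$, and fixes the centre and the other $s_i$. So the rank of this module is invariant under the group $\mu_N^r$ of the cover, and equals $(mN)^{n+r}/N^r$. The subscheme of $H'$ defined by the $s_j-1$ is isomorphic to $I_N$, and has dimension at most $n$ by \eqref{e:gen}. As $H'$ is smooth of dimension $n+r$, the $s_j-1$ form a regular sequence along it. The lemma follows.
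\end{proof}

The terms of $K^\infty$ need not be finitely generated over $\sA[\tau^{\pm1}]$, so we truncate them. For $k\in\N^r$, let $E_k\subset E$ be the $\sA$-submodule generated by the elements
\[\Big(\prod_j z_j^{d_j}w_j^{d'_j}\Big)1_c,\qquad d_j,d'_j\ge0,\quad d_j+d'_j\le k_j.\]
For $J\subset\{1,\dots,r\}$, let $\mathbf 1_J\in\N^r$ be its indicator. If all $k_j\ge1$, the modules $E_{k-\mathbf 1_J}[\tau^{\pm1}]$, placed in homological degree $|J|$, form a subcomplex $K^k\subset K^\infty$. Its terms are finitely generated over $\sA[\tau^{\pm1}]$ and free over $R$.

\begin{lemma}\label{l:trunc}
There is $k$ such that, for every $\zeta$:
\begin{enumerate}
\item the homology of $K^k_\zeta$ is supported on $\pr(\ol I_N)\subset T\times\G_m$;
\item $K^k_\zeta\to K^\infty_\zeta$ is a quasi-isomorphism outside $\pr(\ol I_N\setminus I_N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h_1,\dots,h_r$ be central variables. Let $\sB^h\subset\sB[h]$ be the $\N^r$-graded subalgebra generated over $\sA$ by the elements
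\begin{equation}\label{e:gens}
z_jh_j,\quad w_jh_j,\quad h_j\qquad(1\le j\le r).
\end{equation}
It is an iterated skew polynomial ring over $\sA$, hence noetherian, and $G=\bigoplus_kE_kh^k$ is a finitely generated graded module over it. Each $E_k$ is spanned over $R$ by part of the monomial basis of $E$. Therefore $G$ is $R$-free and
\begin{equation}\label{e:sat}
G_\zeta\subset E_\zeta[h].
\end{equation}

The $N$-th powers of the elements \eqref{e:gens} are central in $\sB^h_\zeta$. We regard them as homogeneous coordinates on $T\times(\P^2)^r$. Localizing at them and taking the part of degree $k$, we obtain from $G_\zeta$ a quasi-coherent sheaf on $T\times(\P^2)^r$. By \eqref{e:sat} it is supported on $\ol H$. Its module of sections over $\wt T$ is $E_\zeta$. Its cohomology is computed by the degree $k$ part of the tensor product $\check C(G_\zeta)$ of the standard \v Cech complexes of the $r$ factors, which lies in degrees $0,\dots,2r$.

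We claim that $G_\zeta\to\check C(G_\zeta)$ is a quasi-isomorphism in degree $k$ as soon as all $k_j$ exceed a bound independent of $\zeta$. For the module $\sB^h_\zeta$ this holds when all $k_j\ge0$: the complex decomposes according to monomials, exactly as for a polynomial ring. Choose a resolution $F_\bullet\to G$ by finitely generated graded free $\sB^h$-modules. It stays exact modulo $q-\zeta$, since $G$ is $R$-free. Suppose that $k$ dominates the degrees of the generators of $F_0,\dots,F_{2r+1}$. In degree $k$, the cone of $F_{\bullet,\zeta}\to\check C(F_{\bullet,\zeta})$ then has cohomology only in degrees $\le-2$. It is quasi-isomorphic to the cone of $G_\zeta\to\check C(G_\zeta)$, which lies in degrees $\ge-1$. This proves the claim.

Choose $k$ such that the claim applies to all $k-\mathbf 1_J$. Then $K^k_\zeta\simeq R\pr_*\sK$, where $\sK$ is the Koszul complex formed by the above sheaves on $T\times(\P^2)^r\times\G_m$. By \eqref{e:binom}, the central element $(f_j-1)h_j^N$ is the product of $(s_j-1)h_j$ and an element commuting with all the $(s_i-1)h_i$. So it kills the Koszul homology, and the homology sheaves of $\sK$ are supported on $\ol I_N$. This gives (1). Outside $\pr(\ol I_N\setminus I_N)$, their support is a closed set contained in $\wt T\times\G_m$. There $R\pr_*\sK$ can be computed on this affine open subset, which gives (2).
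\end{proof}

\subsection{Proof of Theorem \ref{t:quant}}\label{s:proof}
Fix $k$ as in Lemma \ref{l:trunc} and put $Q=H_0(K^k)$. Let $Q^{\rm t}$ be its torsion submodule over $R[\tau^{\pm1}]$. We define
\[Q'=Q/Q^{\rm t},\qquad M'=Q'/(\tau-1)Q',\qquad M=M'/M^{\rm t},\]
where $M^{\rm t}$ is the $R$-torsion submodule of $M'$. Then $M$ is a finitely generated torsion-free $\sA$-module. The construction makes sense over $\Q$ and commutes with extension of scalars to $\C$, so $M$ is defined over $\Q$.

Fix $\zeta$ and put $\hbar=q-\zeta$. The fibre of $\pr(\ol I_N)$ over $\tau=1$ is $\Sigma$. By Lemma \ref{l:trunc} (1), the kernel and the cokernel of $\tau-1$ on $Q'_\zeta$ are therefore supported on $\Sigma$. So is $M_\zeta$, which is a quotient of this cokernel. Hence $M$ is holonomic, by Proposition \ref{p:iso} and Lemma \ref{l:hol}. We compute $c_\zeta(M)$ by exchanging the specializations $\tau=1$ and $q=\zeta$.

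\begin{lemma}\label{l:gen}
Over $\C(\tau)$, the sheaf $Q'_\zeta$ has support of dimension at most $n$, and its $n$-cycle is the generic fibre of $m^{n+r}N^nD_N$.
\end{lemma}

\begin{proof}
We localize $R[\tau^{\pm1}]$ at the prime $(\hbar)$. This gives a discrete valuation ring with residue field $\C(\tau)$, over which $Q^{\rm t}$ is killed by a power of $\hbar$.

Let $y$ be a point of $T_{\C(\tau)}$ whose closure has dimension $\ge n$. By \eqref{e:gen}, it lies outside $\pr(\ol I_N\setminus I_N)$. Lemmas \ref{l:trunc} (2) and \ref{l:open} show that the statement holds with $Q_\zeta=H_0(K^k_\zeta)$ in place of $Q'_\zeta$, and that $H_1(K^k_\zeta)$ vanishes at $y$.

The terms of $K^k$ have no $\hbar$-torsion, so $Q[\hbar]$ is a quotient of $H_1(K^k_\zeta)$ and vanishes at $y$. The quotients $Q[\hbar^{i+1}]/Q[\hbar^i]$ embed in $Q[\hbar]$. Hence $Q^{\rm t}/\hbar Q^{\rm t}$ is a finite extension of subquotients of $Q[\hbar]$, and also vanishes at $y$. Thus $Q_\zeta\to Q'_\zeta$ is an isomorphism at $y$.
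\end{proof}

Let $H_i$ denote the Koszul homology of $Q'$ with respect to $(\hbar,\tau-1)$. Both elements act injectively on $Q'$, so $H_2=0$ and
\begin{align*}
H_0&=Q'_\zeta/(\tau-1)Q'_\zeta=M'_\zeta,\\
H_1&\simeq Q'_\zeta[\tau-1]\simeq M'[\hbar].
\end{align*}
These are coherent sheaves on $T$, supported on $\Sigma$. Let $S\subset T$ be irreducible of dimension $n$, and put $\chi=\ell_S(H_0)-\ell_S(H_1)$.

We first compute $\chi$ from $Q'_\zeta$. A component of its support which strictly contains $S\times\{1\}$ dominates $\G_m$, because $\dim\Sigma\le n$. By Lemma \ref{l:gen}, it has dimension $n+1$. The usual formula for the Herbrand quotient over a one-dimensional local ring \cite[Lemma A.2.7]{Ful} now shows that $\chi$ is the coefficient of $S$ in
\[m^{n+r}N^n\,D_N\cdot\{\tau=1\}.\]
Since $\tau\mapsto\tau^N$ is \'etale and fixes $1$, this cycle is $N^nC$.

We next compute $\chi$ from $M'$. As $M$ is torsion-free, we have $M'[\hbar]=M^{\rm t}[\hbar]$ and an exact sequence
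\[0\to M^{\rm t}_\zeta\to M'_\zeta\to M_\zeta\to0.\]
Therefore
\[\chi=\ell_S(M_\zeta)+\big(\ell_S(M^{\rm t}_\zeta)-\ell_S(M^{\rm t}[\hbar])\big).\]
Only the $\hbar$-primary part of $M^{\rm t}$ contributes to the difference in parentheses. This part has a finite filtration whose quotients embed in $M'[\hbar]$, so are killed by $\hbar$ and have finite length at $S$. The difference is additive in short exact sequences by the snake lemma, and is zero on each of these quotients. Hence it vanishes, and $\chi=\ell_S(M_\zeta)$.

Comparing the two expressions for all $S$, we obtain $c_\zeta(M)=C$. This proves Theorem \ref{t:quant}.\qed

\end{document}
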